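\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\Bm}{{\mathbf B_-}}
\newcommand{\Mob}{{\mathbf{Mob}}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
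\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\length}{length}

\begin{document}
\title[On log canonical flips in characteristic $p$]{On the existence of log canonical flips in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming resolution of singularities, we prove that flips exist for log canonical pairs of every dimension over a perfect field of any characteristic $p>0$. The boundary may have arbitrary rational coefficients, and the contraction need not be extremal. We deduce this from a finite generation theorem for relative log canonical algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The minimal model program (MMP) simplifies a variety by contracting the curves on which the canonical divisor is negative. When such a contraction is small, the program can continue only if its flip exists. The natural setting for this question is the class of log canonical (lc) pairs.

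In characteristic $0$ the answer is complete. Klt flips were constructed in \cite{BCHM10}, and lc flips by Birkar \cite{Birkar12} and by Hacon and Xu \cite{HX13}. The klt case rests on Kawamata--Viehweg vanishing. The lc case also uses the canonical bundle formula and Koll\'ar's gluing theory.

In characteristic $p>0$ both vanishing and the canonical bundle formula fail. Hacon and Xu \cite{HX15} constructed dlt flips of threefolds with standard coefficients for $p>5$. Birkar \cite{Birkar16} removed the condition on the coefficients, lc threefolds were treated in \cite{Waldron18,HNT20}, and Hacon and Witaszek \cite{HW22} added $p=5$. In dimension $4$ there are partial results for $p>5$ which assume resolution of singularities (see \cite{HW23,Waldron26}). Under an assumption of the same kind we prove the following.

\begin{thm}\label{t-flip}
Let $(X,B)$ be an $n$-dimensional lc pair with rational coefficients over a perfect field of characteristic $p>0$. Let $f:X\to Z$ be a small projective birational contraction such that $-(K_X+B)$ is $f$-ample. Assume resolution of singularities \eqref{h-res} in dimension $\le n+3$. Then the flip of $f$ exists.
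\end{thm}

This is a special case of the next result, which is an analogue of a case of the theorem on lc closures in \cite{HX13}.

\begin{thm}\label{t-fg}
Let $(X,B)$ be an $n$-dimensional lc pair with rational coefficients over a perfect field of characteristic $p>0$, and let $f:X\to Z$ be a projective contraction. Assume \eqref{h-res} in dimension $\le n+3$. Suppose that $K_X+B\sim_\Q0$ over a dense open set $U\subset Z$, and that each lc center either meets $f^{-1}(U)$ or is contained in the union of the $f$-contracted $(K_X+B)$-negative curves. Then
$$\bigoplus_{m\ge0}f_*\cO_X(\lfloor m(K_X+B)\rfloor)$$
is a finitely generated $\cO_Z$-algebra.
\end{thm}

Both theorems are conditional, and we have not been able to remove the assumption on resolution. Since the proof uses auxiliary $\PP^1$-bundles, they are conditional even for $n=3$.

\subsection{Sketch of the proof}
Let $\bP$ be the limit of the normalized mobile b-divisors of the multiples of a log canonical divisor. We have to show that $\bP$ is semi-ample.

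Our replacement for vanishing is the inequality \eqref{p-RR}. The formula for $c_1(F_*\cO_X)$ bounds the second term of the Hilbert function of a graded linear series, whether or not the series is finitely generated. On an lc pair this bound has a definite sign. The link between such signs and log canonicity comes from K-stability \cite{Odaka13,BHJ17}.

We use the inequality twice. First we apply it to flat limits of the powers of the ideal of a general point, and find that the coefficients of $\bP$ have bounded denominators \eqref{p-index}. This is modeled on the bounds for Cartier indices obtained from local volumes in characteristic $0$ \cite{BL21,XZ21,HQZ25}. A nef b-divisor with integral coefficients descends to a fixed model \eqref{t-descent}. The toric case of this fact is Thurston's theorem on integral norms \cite{Thurston86}, and a related descent result for b-Cartier divisors in characteristic $0$ is in \cite{Birkar21}. Next we apply the inequality to the sum of the filtrations given by two divisors, a construction borrowed from \cite{XZ21}. This shows that $\bP$ separates points numerically \eqref{p-sep}, and Keel's theorem \cite{Keel99} then gives semi-ampleness.

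These arguments work when the log canonical divisor is already nef near the non-klt locus \eqref{t-sa}. We reach that situation by Shokurov's special termination (cf. \cite{Fujino07}), as is done in \cite{Birkar12,HX13}. The strata of the boundary are log Calabi--Yau fibrations. We always work on their total spaces, so no canonical bundle formula is needed.

\section{Preliminaries}
\subsection{Notation and conventions}
Finite generation can be checked after extending the ground field. We therefore work over an uncountable algebraically closed field $k$ of characteristic $p>0$. We follow \cite{KM98}. In a pair $(X,B)$ the variety $X$ is normal, $B\ge0$ is a $\Q$-divisor and $K_X+B$ is $\Q$-Cartier. Log discrepancies are denoted by $A_{X,B}(v)$. We usually omit pull-backs from the notation.

A \emph{model} of a function field is a normal projective variety with that function field. We view a b-divisor as a function on divisorial valuations. It is \emph{$\Q$-Cartier} if it descends to a $\Q$-Cartier divisor on some model. By taking norms, this can be checked after a finite extension of the function field.

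For a finite dimensional space $V$ of rational functions put $\Mob(V)(v)=-\min_{f\in V}v(f)$. For a $\Q$-Cartier divisor $D$ put
$$\bP(D)=\sup_m\tfrac1m\Mob(H^0(mD)).$$
The section ring of $D$ is finitely generated if and only if $\bP(D)$ is $\Q$-Cartier and semi-ample.

If $P$ is nef, two points are \emph{$P$-equivalent} if they are equal or lie on a connected curve of $P$-degree $0$.

\subsection{Resolution of singularities}
\begin{hyp}\label{h-res}
Let $X$ be a variety over an algebraically closed field of characteristic $p$, and let $\mathcal I\ne0$ be an ideal. There is a blow up $Y\to X$ such that $Y$ is smooth, $\mathcal I\cO_Y$ is invertible, and its zero set together with the exceptional locus is an snc divisor. The center can be chosen disjoint from the open set where $X$ is smooth and $\mathcal I$ defines a divisor with snc support.
\end{hyp}

We assume this from now on. The proof of \eqref{t-sa} for a pair of dimension $n$ uses it in dimension $\le n+2$. In Section \ref{s-mmp} we apply \eqref{t-sa} in dimension $\le n+1$.

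The following replaces Bertini's theorem (cf. \cite{Tanaka17}).

\begin{lemma}\label{l-bertini}
Let $(X,B)$ be a pair, $V$ a free linear system and $c\in\Q_{>0}$. For $m\gg0$ there are $D_1,\dots,D_m\in V$ such that, on the lc locus of $(X,B)$, the pair $(X,B+\frac cm\sum D_i)$ is lc and has the same lc centers as $(X,B)$.
\end{lemma}
\begin{proof}
We may assume that $(X,B)$ is lc. A member containing no lc center has positive lc threshold. As $k$ is uncountable, the members with threshold $\ge\delta$ are dense for some $\delta>0$. Choose the $D_i$ among these so that no point lies on more than $\dim X$ of them. If $2c\dim X\le m\delta$, then $(X,B+\frac{2c}m\sum D_i)$ is lc by convexity.
\end{proof}

\subsection{Volumes and the non-nef locus}\label{ss-vol}
Let $X$ be smooth and projective of dimension $n$. A graded linear series $W_\bullet$ is \emph{birational} if $W_m$ defines a birational map for $m\gg0$. We write $\bM_j=\frac1j\Mob(W_j)$, and limits in $j$ are taken along sufficiently divisible $j$. We denote by $\sigma_v$ and $N_\sigma$ Nakayama's asymptotic orders and negative part, and by $\Bm$ the diminished base locus. The following facts hold in characteristic $p$.
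\begin{enumerate}
\item[(V1)] If $W_\bullet$ is birational, then $\vol(W_\bullet)=\lim n!\dim W_m/m^n$ exists and equals $\lim\bM_j^n$ \cite{LM09,KK12}. We write $\alpha(W_\bullet)=\lim\bM_j^{n-1}$. This is a linear function on $\Q$-Cartier b-divisors, non-negative on the effective ones.
\item[(V2)] The function $\vol$ is $C^1$ on the big cone. Its derivative at $D$ is $n\langle D^{n-1}\rangle$, where $\langle D^{n-1}\rangle$ is the class $\alpha$ of the complete series of $D$ \cite{BFJ09,Cutkosky15}.
\item[(V3)] For $D$ big, $\Gamma$ prime and $b\ge0$, we have $\vol(D-b\Gamma)<\vol(D)$ if and only if $b>\sigma_\Gamma(D)$ \cite{FKL16}.
\item[(V4)] For $D$ pseudo-effective, a subvariety $T$ lies in $\Bm(D)$ if and only if $\sigma_{\ord_T}(D)>0$ \cite{Mustata13}. Hence $D\cdot C>0$ for every curve $C$ which meets $\Bm(D)$ and is not contained in it.
\end{enumerate}

\subsection{Fibered pairs}
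\begin{defn}\label{d-fib}
A projective lc pair $(W,B)$ is \emph{fibered} if there are a contraction $g:W\to Z$, an ample $\Q$-divisor $A$ on $Z$, a $\Q$-divisor $G\ge0$ and a dense open set $U\subset Z$ such that
$$K_W+B\sim_\Q L:=g^*A+G,$$
the support of $G$ is disjoint from $g^{-1}(U)$, and every lc center meets $g^{-1}(U)$.
\end{defn}

A klt pair with $K_W+B$ big is fibered, with $g$ the identity. In general the sections of the multiples of $L$ lie in $k(Z)$, so $\bP(L)$ is pulled back from a b-divisor of $k(Z)$.

\begin{lemma}\label{l-num}
For a fibered pair, $\sigma_v(L)=L(v)-\bP(L)(v)$ for every divisorial valuation $v$.
\end{lemma}
\begin{proof}
The inequality $\le$ is clear, and both sides vanish if $v$ is trivial on $k(Z)$. Otherwise let $\mathcal S$ be the finite set consisting of $v$, the components of $G$, and the prime divisors of $W$ whose image has codimension $\ge2$. Choose smooth models $W'\to Z'$ on which the members of $\mathcal S$ and their restrictions to $k(Z)$ are divisors.

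Let $H$ be a general ample divisor on $W$, and let $s\in H^0(m(L+\theta H))$ be a non-zero rational function. Let $y$ be the divisor of $Z'$ under a member of $\mathcal S$. Consider the numbers $\ord_\Gamma(s)/\mult_\Gamma(y)$, where $\Gamma\subset W'$ runs over the divisors dominating $y$. The horizontal poles of $s$ are bounded by $m\theta H$. So by Zariski's lemma on a general surface section, these numbers differ from each other by $O(\theta m)$.

Restrict $s$ to a general complete intersection $T\subset W'$ of dimension $\dim Z$, and let $c\in k(Z)^*\otimes\Q$ be its norm to the power $1/\deg(T/Z)$. For $y$ as above, $\ord_y(c)$ is a weighted average of the numbers just considered. Along the other prime divisors of $Z$, the poles of $c$ are bounded by $mA+m\theta H_T$, where $H_T\ge0$ has fixed degree. Multiply $c$ by a $\Q$-section of $C\theta mA$ which vanishes on $m\theta H_T$ and to high enough order along the centers of the $y$, where $C$ is independent of $\theta$. We get a $\Q$-section of $m(1+C\theta)L$ on which $v$ has the value $v(s)+O(\theta m)$. Now let $\theta\to0$.
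\end{proof}

\section{On the second term of the Hilbert function}
\subsection{Graded linear series}
\begin{lemma}\label{l-RR}
Let $X$ be smooth and projective of dimension $n\ge2$.
\begin{enumerate}
\item If $W_\bullet$ is birational and $\alpha=\alpha(W_\bullet)$, then
$$n!\dim W_m\le\vol(W_\bullet)m^n-\tfrac n2(K_X\cdot\alpha)m^{n-1}+o(m^{n-1}).$$
\item Fix a closed cone in the span of finitely many divisors, all of whose non-zero elements are big. For integral $D$ in this cone,
$$n!\,h^0(D)=\vol(D-\tfrac12K_X)+o(\|D\|^{n-1}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a vector bundle $\cE$ on a model of $k(X)$, let $W_m(\cE)$ be the space of rational sections $s$ such that, for some $j$, we have $v(s)+m\bM_j(v)\ge0$ for all $v$. Let $w_m(\cE)$ be its dimension, and put $w_m=w_m(\cO)$. The series $W_\bullet(\cO)$ contains $W_\bullet$, and has the same volume by (V1). We claim that
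$$w_m(\cE)={\rm rk}(\cE)\,w_m+\frac{c_1(\cE)\cdot\alpha}{(n-1)!}m^{n-1}+o(m^{n-1}).\eqno{(*)}$$

For line bundles it suffices to compare $G$ and $G-H$, where $G$ is a divisor on a smooth model and $H$ is a very general very ample divisor on it. The pull-back of $H$ to each of the countably many models carrying the $\bM_j$ is prime. So $W_m(G-H)$ is the kernel of the restriction of $W_m(G)$ to $H$. Call the image $R_m(G)$. The series $R_\bullet(0)$ is birational, and has volume $H\cdot\alpha$ by (V1). For a suitable $j$, both $W_j(G)$ and $W_j(-G)$ contain sections not vanishing on $H$. They give injections $R_{m-j}(0)\to R_m(G)\to R_{m+j}(0)$. This proves $(*)$ in rank one.

On a higher model, $\cE$ has a filtration whose quotients are line bundles. Since $W_m$ is left exact, we get $\le$ in $(*)$. Applying this to $\mathcal Q$ in an exact sequence of bundles $0\to\cE\to\cO(H)^{\oplus a}\to\mathcal Q\to0$ gives $\ge$.

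Now take $\cE=F_*\cO_X$. Its dual is $F_*\cO_X((1-p)K_X)$, so $c_1(\cE)\equiv\frac12p^{n-1}(p-1)K_X$. Write a rational section as $\sum g_i^pe_i$, with $e_i\in\cO_X$ a local basis. This shows that $W_m(\cE)\subset W_{pm}(\cO)$. Put
$$\varphi(m)=m^{-n}\left(n!\,w_m+\tfrac n2(K_X\cdot\alpha)m^{n-1}\right).$$
Then $(*)$ gives $\varphi(m)\le\varphi(pm)+o(1/m)$. Summing over $m,pm,p^2m,\dots$ we obtain $\varphi(m)\le\vol(W_\bullet)+o(1/m)$.

(2) Repeat the argument with $H^0(\cE\otimes\cO(D))$ in place of $W_m(\cE)$. The estimate for the restrictions to $H$ is uniform on the cone. Indeed, if $D_i/\|D_i\|$ converges, we can enclose the $D_i$ between multiples of two fixed rational classes close to the limit, with big differences, and use the continuity in (V2). This time $H^0(F_*\cO_X\otimes\cO(D))=H^0(pD)$, so the recursion is an equality.
\end{proof}

\subsection{Filtrations on log canonical pairs}
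Let $(Y,B)$ be a projective pair of dimension $n\ge2$ with $K_Y+B\sim_\Q\kappa D$, where $D$ is big and $\kappa>0$. Below $m$ is sufficiently divisible. Let $F^a$ be a decreasing multiplicative filtration of the spaces $U_m=H^0(mD)$, with $F^aU_m=U_m$ for $a\le0$. Fix $s\in\Q_{>0}$. For a subspace $U'\subset U_m$ put
$$\Sigma(U')=\sum_{a=1}^{sm}\dim U'/(U'\cap F^aU_m).$$
Fix a $\Q$-divisor $0\le B_1\le B$, and let $U_m^\epsilon\subset U_m$ consist of the sections vanishing on $\epsilon mB_1$. For small rational $\epsilon\ge0$ put
$$e(\epsilon)=\lim\Sigma(U^\epsilon_m)/m^{n+1},\qquad e=e(0).$$
The limits exist by (V1), applied to the series constructed in the next proof.

\begin{prop}\label{p-RR}
Suppose that $(Y,B)$ is lc near the base locus of $F^{sm}U_m$ for some $m$, and that $\Sigma(U_m)\le em^{n+1}+bm^n+o(m^n)$ along an infinite sequence of $m$. Then
$$e(\epsilon)\ge e-\epsilon\big(2b+\kappa(n+1)e\big)-o(\epsilon).$$
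For fixed $Y$, $B_1$ and $s$, the error term depends only on the class of $D$, and it is uniform on compact sets of big classes.
\end{prop}
\begin{proof}
For a prime divisor $\Gamma$ over $Y$ put $\theta(\Gamma)=n\Gamma\cdot\langle D^{n-1}\rangle$, and extend linearly. By (V2), $\theta(\Gamma)=0$ if $\Gamma$ is exceptional or $\sigma_\Gamma(D)>0$. By \eqref{l-RR} on a resolution,
$$n!\dim U_m=\vol(D)m^n+\tfrac12\big(\theta(B)-n\kappa\vol(D)\big)m^{n-1}+o(m^{n-1}).$$

Let $B''$ be the positive part of the crepant pull-back of $B$ to a log resolution, and fix $0<\eta\ll1$. After blowing up strata \cite[2.36]{KM98} we get a smooth model $Y'$ and $B'\ge0$ with the following properties: the push-forward of $B'$ is at most $B$, we have $K_{Y'}+B'\ge K_Y+B-\eta B''$, and over the lc locus the components of $B'$ are smooth and disjoint, with coefficients $<1$.

Let $\Phi$ be a fiber of $Y'\times\PP^1\to\PP^1$, and consider the birational series
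$$W_m=\bigoplus_{i=0}^{(s+1)m}F^{sm-i}U_m\cdot t^i\subset H^0\big(m(D+(s+1)\Phi)\big).$$
Its codimension is $\Sigma(U_m)$, so its volume is
$$v=(n+1)\big((s+1)\vol(D)-n!\,e\big).$$
Let $\alpha=\alpha(W_\bullet)$. Then $\Phi\cdot\alpha=\vol(D)$ and $D\cdot\alpha\ge v-(s+1)\vol(D)$.

Call a smooth model $\mathcal Y\to Y'\times\PP^1$ \emph{admissible} if it is an isomorphism outside the preimage of the base locus in the statement. Each $\bM_j$ descends to an admissible model. For a divisor $\Gamma$ on $Y'$, let $\Gamma_{\mathcal Y}$ be the strict transform of $\Gamma\times\PP^1$. For $\Gamma\ge0$ the numbers $\Gamma_{\mathcal Y}\cdot\alpha$ decrease with $\mathcal Y$. Let $\rho(\Gamma)$ be their infimum over admissible models. It is additive in $\Gamma$.

Over the lc locus, $(Y'\times\PP^1,B'\times\PP^1)$ is canonical. Hence for admissible $\mathcal Y$,
$$-K_{\mathcal Y}\cdot\alpha\le B'_{\mathcal Y}\cdot\alpha-\kappa D\cdot\alpha+2\vol(D)+O(\eta).$$
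Apply (\ref{l-RR}.1) on $\mathcal Y$ to $\dim W_m=((s+1)m+1)\dim U_m-\Sigma(U_m)$. Comparing the coefficients of $m^n$ gives
$$(s+1)\big(\theta(B)-n\kappa\vol(D)\big)+2\vol(D)-2\,n!\,b\le-K_{\mathcal Y}\cdot\alpha.$$
Therefore
$$\rho(B')\ge(s+1)\theta(B)-n!\big(2b+\kappa(n+1)e\big)-O(\eta).\eqno{(1)}$$

For $\Theta\ge0$ on $Y'$, let $W^\Theta_m\subset W_m$ consist of the sections vanishing on $m(N_\sigma(D)+\Theta)\times\PP^1$. We take $\Theta$ small, so that this series is birational. The multiplicity of the fixed part of $W_j$ along $\Gamma\times\PP^1$ is $j\sigma_\Gamma(D)+o(j)$. So on an admissible model carrying $\bM_j$ we have $\bM_j^\Theta\le\bM_j-(1-o(1))\Theta_{\mathcal Y}$. Thus $\limsup\bM_j^\Theta\cdot\alpha\le v-\rho(\Theta)$. The Khovanskii--Teissier inequality now gives
$$\vol(W^\Theta_\bullet)\le v\,(1-\rho(\Theta)/v)^{n+1}.\eqno{(2)}$$

On the other hand, counting conditions, we have
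$$v-\vol(W_\bullet^\Theta)\le(n+1)(s+1)\big(\vol(D)-\vol(D-N_\sigma(D)-\Theta)\big).$$
Taking $\Theta=\epsilon\Gamma$ with $\epsilon\to0$, we find $\rho(\Gamma)\le(s+1)\theta(\Gamma)$ for every prime $\Gamma$. Let $B_2$ be the part of the strict transform of $B_1$ outside the support of $N_\sigma(D)$. Then $\theta(B_2)=\theta(B_1)$, and (1) implies
$$\rho(B_2)\ge(s+1)\theta(B_1)-n!\big(2b+\kappa(n+1)e\big)-O(\eta).$$

Finally, $W_\bullet^{\epsilon B_2}$ contains the series built in the same way from $U^\epsilon_\bullet$. So (2) gives
$$(s+1)\vol(D-\epsilon B_1)-n!\,e(\epsilon)\le(s+1)\vol(D)-n!\,e-\epsilon\rho(B_2)+O(\epsilon^2).$$
The constant in $O(\epsilon^2)$ is uniform, since $v\ge\vol(D)$ and $\rho(B_2)\le(s+1)\theta(B_1)$. By (V2), $\vol(D-\epsilon B_1)=\vol(D)-\epsilon\theta(B_1)+o(\epsilon)$ uniformly. We conclude by letting $\eta\to0$.
\end{proof}

\subsection{Separation of divisors}
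Let $E\ne E'$ be prime divisors on a smooth projective variety $Y$. For any line bundle, let $F^a$ be the span of the sections $f$ with $\ord_Ef+\ord_{E'}f\ge a$. We say that an effective $\Q$-divisor $B$ has \emph{weight $\ge\gamma$} if, for some $m$, the section defining $mB$ lies in $F^{\gamma m}$.

\begin{prop}\label{p-sep}
Let $(Y,B)$ be lc, with $Y$ smooth and projective of dimension $n\ge2$. Suppose that $D=K_Y+B\sim_\Q P+N$, where $P$ is nef and $N=N_\sigma(D)$. Suppose that $B$ has weight $\ge\gamma$, that $D-\gamma E$ and $D-\gamma E'$ are pseudo-effective, and that
$$\gamma>\mult_EN+\mult_{E'}N+3.$$
Then $P-E$ is pseudo-effective and $E'\not\subset\Bm(P-E)$. A very general point of $E'$ is not $P$-equivalent to any point of $E$.
\end{prop}
\begin{proof}
We first show that
$$\sigma_{E'}(D-aE)=\sigma_{E'}(D)\quad\text{if } a\ge0\text{ and }a+\sigma_{E'}(D)<\gamma-2.\eqno{(3)}$$
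By adding a small ample divisor to $B$ \eqref{l-bertini} and passing to the limit, we may assume for this that $D-\gamma E$ and $D-\gamma E'$ are big. Put
\begin{align*}
n!\,I(G;a,b)={}&\vol(G)-\vol(G-aE)\\&-\vol(G-bE')+\vol(G-aE-bE'),
\end{align*}
$$J(G;s)=\int_0^sI(G;a,s-a)\,da.$$
For $s<\gamma$ and $G$ near $D$, the function $J$ is $C^1$. It is homogeneous of degree $n+1$.

Let $I_a$ and $I'_b$ be the subspaces of $U_m$ defined by $\ord_E\ge a$ and $\ord_{E'}\ge b$. A basis adapted to both filtrations shows that
$$\Sigma(U_m)=\sum_{a=1}^{sm}\codim(I_a+I'_{sm+1-a}).$$
By (\ref{l-RR}.2), the $a$-th term is $I(mD-\frac12K_Y;a,sm+1-a)+o(m^{n-1})$. The function $I$ vanishes when $a=0$ or $b=0$, so the trapezoid rule gives
$$\Sigma(U_m)=J(mD-\tfrac12K_Y;sm+1)+o(m^n).$$
In particular $I\ge0$ and $\partial_sJ\ge0$. In the notation of \eqref{p-RR} we have $e=J$ and $2b=2\partial_sJ-\partial_{K_Y}J$, evaluated at $(D;s)$.

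Take $B_1=B$. Multiplication by the equation of $\epsilon mB$ raises the filtration by $\epsilon\gamma m$. Hence $e(\epsilon)\le J(D-\epsilon B;s-\epsilon\gamma)$, and \eqref{p-RR} gives
$$\partial_BJ+\gamma\,\partial_sJ\le2\partial_sJ-\partial_{K_Y}J+(n+1)J.$$
By Euler's identity, $(n+1)J=\partial_DJ+s\partial_sJ$. So $(\gamma-2-s)\partial_sJ\le0$. It follows that $J(D;s)=0$ for $s<\gamma-2$, and so $I(D;a,b)=0$ for $a+b<\gamma-2$. By (V3) this implies (3).

Take $a=\mult_EN+1$ and $N_0=N-(\mult_EN)E$. Then $D-aE\sim_\R(P-E)+N_0$ and $N_0\le N_\sigma(D-aE)$. So $P-E$ is pseudo-effective, and $\sigma_{E'}(P-E)=0$ by (3). By (V4), $E'\not\subset\Bm(P-E)$. Again by (V4), a $P$-trivial curve which meets $E\cup\Bm(P-E)$ is contained in this set. This gives the last assertion.
\end{proof}

\section{Rationality of the limiting b-divisor}
\subsection{Integral nef b-divisors}
A b-divisor $\bP$ is \emph{nef} if its trace $\bP_X$ on every smooth model $X$ lies in the closed movable cone. By the negativity lemma we then have $\bP\le\bP_X$ as b-divisors, and $\sigma_v(\bP_X)\le\bP_X(v)-\bP(v)$. So $\bP$ is a coefficientwise limit of mobile parts of the divisors $\bP_X+(\text{small ample})$. It follows that pull-backs and norms of nef b-divisors under finite field extensions are nef.

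\begin{thm}\label{t-descent}
A nef b-divisor with integral coefficients is $\Q$-Cartier.
\end{thm}
\begin{proof}
We use induction on the dimension $n$. The case $n\le1$ is clear.

\smallskip\noindent\textbf{Step 1: reduction to a family of lines.}
Write the function field as a finite extension of $F(x)$, where $F$ has transcendence degree $n-1$. Suppose that the norm of $\bP$ is $\Q$-Cartier. Then the sum of the conjugates of $\bP$ descends to a smooth model of the normal closure. Each conjugate is bounded by its trace, so each descends. Thus we may assume that the field is $F(x)$.

Fix a smooth model $Y_0$ of $F$. We may assume that $\bP=\bP'+H$, with $\bP'$ nef and $H$ very ample on $Y_0\times\PP^1$. We may also assume that on the generic fiber $\PP^1_F$ we have $\bP=d\cdot\infty$.

Let $Y$ be a smooth model over $Y_0$, and let $H_Y$ be very ample on $Y$. As $X$ runs over the smooth models dominating $Y\times\PP^1$, the numbers $\bP_X^2\cdot H_Y^{n-2}$ are non-negative integers. Choose $X$ to minimize this number. The exceptional curves of a birational morphism of surfaces have a negative definite intersection matrix. So $\bP$ descends to $X$ over every point of codimension $\le1$ of $Y$. We say that such an $X$ is \emph{adapted} to $Y$.

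\smallskip\noindent\textbf{Step 2: lattices.}
Let $y$ be a divisorial valuation of $F$, extended to $\bar F$. Write $|\cdot|=e^{-y}$, and let $\bar\cO_y\subset\bar F$ be the valuation ring. The divisorial valuations $u$ of $\bar F(x)$ over $y$ correspond to discs in $\bar F$. Let $r(u)$ be the radius of the disc.

By Step 1, $\bP$ is a relatively nef divisor on a regular model of $\PP^1_F$ over $\cO_y$. It is relatively free by \cite[12.1]{Lipman69}. So it is generated by two polynomials $F_1,F_2\in F[x]$ of degree $d$. Let $D(b_i,r_i)$, for $1\le i\le d$, be the preimages of the Gauss point under $F_1/F_2$, counted with multiplicity. Then (see \cite[Ch.~9]{BR10})
$$e^{\bP(u)}=\max(|F_1|_u,|F_2|_u)=|c|\prod_i\max(|x-b_i|_u,r_i)$$
for some $c\in F$. The reduction of $F_1/F_2$ at each of these discs is non-constant. So we may take $b_i$ to be a root of $F_1-\lambda_iF_2$, with $\lambda_i\in k$ general, avoiding any given finite set of residue classes of its disc. In particular we arrange that $|b_i|\ge r_i$, and $|b_i-b_j|\ge r_i$ for $j\ne i$.

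Define
$$\Lambda_y=\{G\in\bar F[x]_{\le d}\ :\ |G/x|_u\,r(u)\le e^{\bP(u)}\text{ for all }u\}.$$
Put $F_0=c\prod(x-b_i)$. We claim that the polynomials
$$G_b=F_0\cdot x/(x-b),\qquad b\in\{0,b_1,\dots,b_d\},$$
form an $\bar\cO_y$-basis of $\Lambda_y$. They lie in $\Lambda_y$ because $r(u)\le|x-b|_u$. Conversely, the coefficient of $G_b$ in $G\in\Lambda_y$ is the residue at $b$ of $G\,dx/(xF_0)$. At the disc $D(b_i,r_i)$ we have $|F_0|=e^{\bP}$, so this form has norm $\le1$ there, where $|dx|_u=r(u)$. Its only pole in the residue class of $b_i$ is $b_i$. So the residue is integral. For $b=0$ use a small disc around $0$.

There are two consequences. First, $\Lambda_y$ has a basis over an extension of $F$ of degree $\le d^d$. Second, choosing the $b_i$ general with respect to $u$, we get
$$\max_{G\in\Lambda_y}\log|G|_u=\bP(u)+\log\max\Big(1,\max_i\frac{|x|_u}{\max(|x-b_i|_u,r_i)}\Big).\eqno{(4)}$$
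The last term does not change if we replace $\bP$ by $2\bP$.

\smallskip\noindent\textbf{Step 3: global polynomials.}
For a smooth model $Y$, let $\Lambda(Y)$ be the set of polynomials over the perfect closure of $F$ which lie in $\Lambda_{y'}$ for every $y'$ over a prime divisor of $Y$. We claim that for every $y$, the $\bar\cO_y$-span of $\Lambda(Y)$ contains $a\Lambda_y$ for elements $a$ with $y(a)$ arbitrarily small.

Let $X$ be adapted to a model which dominates $Y$ and on which $y$ is a divisor. For $q=p^e$ define
$$T\Big(\sum a_ix^i\Big)=\sum a_{qi}^{1/q}x^i.$$
This is the $e$-th iterate of the Cartier operator on the forms $\Phi\,dx/x$. By reducing to the Gauss point, we see that it sends a form of $u$-norm $\le\rho^q$ to a form of $u$-norm $\le\rho$. Hence $T(H^0(X,q\bP_X))\subset\Lambda(Y)$. Note also that $G_b=T(F_0^{q-1}G_b)$.

Let $E\ge0$ be exceptional and anti-ample over $Y_0\times\PP^1$. It does not meet the generic fiber. By (V4), $\Bm(\bP'_X)$ does not meet $X\times\Spec\cO_y$. So for small $\epsilon\in\Z[1/p]$ and a large power $m$ of $p$, the system $|m(\bP_X-\epsilon E)|$ is very ample there.

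Let $\pi$ be a uniformizer of $y$, and let $\cO'$ be a finite extension of $\cO_y$ whose fraction field contains the $b_i$. Let $\mathcal A$ be the graded $\cO'$-algebra generated by the sections of $m(\bP_X-\epsilon E)$. There is a $C$, independent of $\epsilon$, such that $\pi^{C\epsilon q+C}F_0^{q-1}G_b$ is integral over $\mathcal A$ for all $q\ge m$. In large degrees the normalization of $\mathcal A$ lies in $\pi^{-C'}\mathcal A$, with $C'$ independent of $q$. Apply $T$, then let $q\to\infty$ and $\epsilon\to0$. This proves the claim.

\smallskip\noindent\textbf{Step 4: the lattices form a vector bundle.}
Each $\Lambda_y$ has a basis of polynomials of degrees $0,\dots,d$. Let $c_j(y)$ be the value of the leading coefficient of the one of degree $j$. The function $\mathbf D_j=-(c_j+\dots+c_d)$ is a b-divisor of $F$, since $\Lambda_y=\bar\cO_y[x]_{\le d}$ for almost all divisors of a given model. It has bounded denominators by Step 2.

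Take $d-j+1$ elements of $\Lambda(Y)$, and form the determinant of their coefficients in degrees $j,\dots,d$. This is a $\Q$-section of the trace of $\mathbf D_j$ on $Y$. By Step 3, its value at any given $y$ can be made less than $-\mathbf D_j(y)+\epsilon$. So $\mathbf D_j$ is nef. By induction, all the $\mathbf D_j$ descend to a smooth model $Y$.

We work on a small affine open set $\Spec R\subset Y$. There are $\gamma_j\in\bar F$ with $y(\gamma_j)=c_j(y)$ for all $y$ centered on it. Let $R^+$ be the integral closure of $R$ in $\bar F$. On an open subset, call a polynomial \emph{regular} if it lies in $\Lambda_y$ for all $y$ over the prime divisors of that subset. We show by induction on $j$ that, locally, there is a regular polynomial $G_j$ of degree $j$ with leading coefficient $\gamma_j$.

Given $G_0,\dots,G_{j-1}$, the regular polynomials of degree $<j$ form the free $R^+$-module on them. By weak approximation, $G_j$ exists near every prime of height one. Suppose that $\fp$ is a minimal prime near which it does not exist, and localize at $\fp$. The local choices on the punctured spectrum are defined over a finite normal extension $R'$ of $R$. They give an obstruction class in $H^2_\fp(R')^{\oplus j}$, and it suffices to show that this class dies in $R^+$.

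If $\fp$ has height $\ge3$, this holds because local cohomology below the dimension is killed by a finite extension \cite[2.1]{HL07}.

Suppose that $\fp$ has height $2$. Choose a determinant as above of the form $\delta\gamma_j\cdots\gamma_d$, where $\delta\in R^+$ has a power in $R$ and $\ord_\fp(\delta)$ is arbitrarily small. Combine the $d-j+1$ polynomials using the cofactors, and divide by $\gamma_{j+1}\cdots\gamma_d$. We get a regular polynomial of degree $j$ with leading coefficient $\delta\gamma_j$. So $\delta$ annihilates the obstruction. Represent a component of the obstruction by $a\in R'$ modulo a parameter ideal $I$. Then $\delta a\in IR^+$ for elements $\delta$ of arbitrarily small order. By \cite[3.1]{HH91}, applied to the completions of $R'$, the element $a$ lies in the tight closure of $I$. For parameter ideals, tight closure equals plus closure \cite[5.1]{Smith94}. So $a\in IR^+$, and the obstruction dies.

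By normality, $\Lambda(Y)\subset\bigoplus R^+G_j$. By Step 3, $\Lambda_y\subset\bigoplus\bar\cO_yG_j$ for every $y$ centered on $\Spec R$. The two lattices have the same determinant, so they are equal. Thus the left side of (4) is $\max_j\log|G_j|_u$, which is $\Q$-Cartier. Apply this to $2\bP$ and to $\bP$, and subtract.
\end{proof}

\subsection{Bounded denominators}
\begin{prop}\label{p-index}
Let $(W,B)$ be a fibered pair such that $\Bm(L)$ is disjoint from $\Nklt(W,B)$. Then the b-divisor $\bP(L)$ of $k(Z)$ has rational coefficients with bounded denominators.
\end{prop}
\begin{proof}
We may assume that $d=\dim Z\ge1$. Choose $r_0$ such that $L_1=r_0L$ is Cartier and $r_0A$ is very ample. Put $S_j=H^0(jL_1)\subset k(Z)$. There is a $c>0$ with $\dim S_j\ge cj^d$.

On a fixed log resolution, the members of $|jL_1|$ have multiplicities $O(j)$. So there is an $\alpha\in(0,1)$ such that $(W,B+\frac\alpha j\Gamma)$ is lc outside $\Nklt(W,B)$, for all $j$ and all $\Gamma\in|jL_1|$. Put $\gamma=d+2$. Fix an integer $C_0$ with $(C_0-1)c(\alpha/2\gamma)^d>2$, and put $R=18(d+2)!\,\gamma C_0$.

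Let $y$ be a divisorial valuation of $k(Z)$ with value group $\Z$, and let $\tau=\bP(L_1)(y)$.

\smallskip\noindent\textbf{Step 1: reduction.}
Let $\mathcal W$ be the closure of the generic fiber $W_\eta$ in $W\times\Spec\cO_y$. The minimum of $L_1(v)$ over the extensions $v$ of $y$ is attained at a component of the special fiber of the normalization of $\mathcal W$. The multiplicities of these components are bounded by the degree of $W_\eta$. So this minimum has bounded denominator. If the special fiber meets $\Nklt(W,B)$, then $\sigma_v(L)=0$ for some extension $v$, and $\tau$ equals the minimum by \eqref{l-num}.

We may therefore assume that the special fiber does not meet $\Nklt(W,B)$. Suppose that $\tau$ is not a rational number with denominator $\le R$. By Dirichlet's theorem, there is a fraction $\tau'$ with exact denominator $r>R$ such that $|\tau-\tau'|\le r^{-2}$. We will derive a contradiction.

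Extend $y$ to the Gauss valuation $\nu$ of $K=k(Z)(z)$ with $\nu(z)=\tau'$. Choose $u_0\in S_{m_0}z^{m_0}$ with $|\nu(u_0)|\le2m_0/r^2$. Let $H$ be a large multiple of a fixed ample divisor on $W$, to be specified later. Put
$$V_m=H^0(W_\eta,mH)\otimes_{k(Z)}K,\qquad\chi(m)=\dim_KV_m,$$
$$T_{j,m}=H^0(W,jL_1+mH)z^j\subset V_m.$$
The letter $q$ denotes a power of $p$.

\smallskip\noindent\textbf{Step 2: flat limits.}
Let $\K=k((t^{1/r}))$, with valuation ring $\cO$. Take a very general formal arc transversal to the divisor $y$, and a very general unit $\phi\in k[[t]]$. They give an embedding $K\subset\K$ with $k(Z)\subset k((t))$ and $z=t^{\tau'}\phi$. We may assume that $\ord_t=\nu$ on any countable set chosen in advance.

Let $I$ be the kernel of $K\otimes_k\K\to\K$. For a finite dimensional $k$-subspace $U\subset V_m$, let $F^aU\subset U$ be the reduction of
$$(U\otimes_k\cO)\cap I^a(V_m\otimes_k\K)$$
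modulo the maximal ideal of $\cO$. These filtrations are compatible with products and inclusions. We have
$$\codim F^aU\le\binom{a+d}{d+1}\chi(m).\eqno{(5)}$$
Equality holds if $a\le q$ and $U$ spans $V_m$ over $K^q$.

Let $\Lambda(U)$ be the $\cO^q$-span of $U$ in $V_m\otimes_{K^q}\K^q$. Since $I^{[q]}\subset I^q$, the kernel of $U\to\Lambda(U)\otimes_{\cO^q}k$ lies in $F^qU$. So if $U''\subset U'$ both span $V_m$ over $K^q$, then
$$\dim U'/(U''+F^qU')\le\length\Lambda(U')/\Lambda(U'').\eqno{(6)}$$
Let $R_\nu\subset K$ be the valuation ring of $\nu$. For the countably many finite sums of the $T_{j,m}$, these lengths can be computed with $R_\nu^q$-spans in $V_m$, by the choice of the arc.

Finally, by Step 1 the limit of the fibers along the arc is disjoint from $\Nklt(W,B)$. So for a fixed sufficiently ample $H_1$, the system $F^1H^0(W,H_1)$ has no base point on $\Nklt(W,B)$.

\smallskip\noindent\textbf{Step 3: a special element.}
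Let $q_0\gg0$ be a power of $p$, and let $U=\bigoplus_{j<C_0q_0}S_jz^j\subset V_0$. The powers of $z$ define compatible $\Z/q_0r$-gradings of $K$ and $\K^{q_0}$. The part of $\K^{q_0}$ of degree $0$ is $k((t^{q_0}))$. Here we use that $r$ is the exact denominator of $\tau'$. The ring $\cO^{q_0}$, its maximal ideal and $\Lambda(U)$ are graded. As $r\ge C_0$, the kernel of $U\to\Lambda(U)\otimes k$ is therefore the sum of its intersections with the $S_jz^j$. Its codimension is at most $q_0^{d+1}$.

For $q_0\le j<C_0q_0$, the space $S_jz^j$ contains a subspace $S_iz^iu_0^l$ with $\alpha q_0/2\gamma\le i\le\alpha q_0/\gamma$. By the choice of $C_0$, one of these subspaces meets the kernel. We obtain $0\ne f\in S_iz^i$ and $u=u_0^l$ such that
$$fu\in F^{q_0}U,\qquad i\le\alpha q_0/\gamma,\qquad|\nu(u)|\le2C_0q_0/r^2.\eqno{(7)}$$

\smallskip\noindent\textbf{Step 4: a bound on lengths.}
For an integer $x$ and a number $0<\ell<x$, put $U_m(\ell)=\bigoplus_{|j-xm|\le\ell m}T_{j,m}$. We claim that there is an integer $T\ge4(d+1)$, independent of $H$, with the following property. There are arbitrarily large $x$ such that, for infinitely many $q$, the space $U_q(d+1)$ spans $V_q$ over $K^q$ and
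$$\length\Lambda(U_q(T))/\Lambda(U_q(d+1))\le\frac{4T}r\,q^{d+1}\chi(q).\eqno{(8)}$$

Let $\Lambda_j$ be the $R_\nu$-span of $T_{j,q}$. For two $R_\nu$-lattices, let $[\Lambda:\Lambda']$ be the valuation of the determinant of a basis of $\Lambda'$ relative to a basis of $\Lambda$, divided by $\chi(q)$. The corresponding length over $R_\nu^q$ is $[\Lambda:\Lambda']\,rq^d\chi(q)$. We write $t^a$ for an element of $K$ whose value is $a+O(1)$.

The space $S_1z$ contains a $p$-basis of $K$. The monomials in it with exponents $<p$ span an $R_\nu^p$-lattice containing a non-zero ideal of $R_\nu$. By iteration, those with exponents $<q$ span an $R^q_\nu$-lattice containing $t^{Cq}R_\nu$, where $C$ depends only on $\nu$. Hence
$$\Lambda(U_q(d+1))\supset t^{Cq}\Lambda_{xq}.$$
Each $S_iz^i$ contains an element of value $\le i/r^2+o(i)$. Hence
$$\Lambda(U_q(T))\subset t^{-2Tq/r^2-o(q)}\Lambda_{(x+T)q}.$$

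It remains to compare $\Lambda_{(x+T)q}$ with $\Lambda_{xq}$. Put
$$\mu_q(x)=\tfrac1q[\Lambda_{xq}:\Lambda_0]+x(\tau'-\tau).$$
Multiplying by elements of $S_{xq}$ shows that $\liminf_q\mu_q(x)\ge0$. Let $v$ be one of the finitely many valuations over $y$ which define the normalization of the graded algebra $\cO_y[H^0(W,H)]$. By \eqref{l-num}, every section of $q(xL_1+H)$ has $v$-value at least $-q(x\tau+o(x))$. The normalization is finite, so $\limsup_q\mu_q(x)\le o(x)$.

Now sum the differences of $\mu_q$ over a long arithmetic progression of step $T$. We find arbitrarily large $x$ with $\mu_q(x+T)-\mu_q(x)\le1$ for infinitely many $q$. For these, the length in (8) is at most $r(C+2+3T/r^2)q^{d+1}\chi(q)$. So any $T\ge\max(r^2(C+2),4(d+1))$ will do.

\smallskip\noindent\textbf{Step 5: the contradiction.}
Let $Y=\PP_W(\cO\oplus\cO(L_1))$, with disjoint sections $T_0$ and $T_\infty\sim T_0+L_1$, and let $n=\dim Y$. For $\ell\in[d+1,T]\cap\Z[1/p]$ we have $U_m(\ell)=H^0(Y,mD_\ell)$, where
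$$D_\ell=xL_1+H_\ell,\qquad H_\ell=H-\ell L_1+2\ell T_\infty.$$
Write $\chi(m)=\chi_0m^{n-d-1}(1+\chi_1/2m+O(m^{-2}))$. Choose $H$ so large that $\chi_1\le\frac12$ and all the $H_\ell-H_1$ are ample.

Let $B_1$ be $\gamma/q_0$ times the divisor of the section $f$. By (7), the pair $(Y,B+B_1+T_0+T_\infty)$ is lc outside the preimage of $\Nklt(W,B)$. Its log canonical divisor is $\Q$-linearly equivalent to $\kappa xL_1$, where $\kappa x$ does not depend on $x$. By \eqref{l-bertini} we may add a divisor of class $\kappa H_\ell$ without changing the lc locus. The log canonical class is then $\kappa D_\ell$. Choose $x$ in Step 4 so large that $\kappa(n+1)\le\frac12$.

We apply \eqref{p-RR} with $s=1$. The space $F^mU_m(\ell)$ contains
$$(F^1H^0(H_1))^m\cdot H^0(m(D_\ell-H_1)).$$
By Step 2 and the assumption on $\Bm(L)$, it has no base point over $\Nklt(W,B)$ for divisible $m$. Equality holds in (5) for $m=q$, so $\Sigma(U_q(\ell))=\binom{q+d+1}{d+2}\chi(q)$. Thus $e=\chi_0/(d+2)!$ and $2b=((d+1)(d+2)+\chi_1)e$. We obtain
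$$e(\epsilon)/e\ge1-\epsilon\big((d+1)(d+2)+1\big)-o(\epsilon),\eqno{(9)}$$
uniformly in $\ell$.

Fix a small $\epsilon\in\Z[1/p]$, and put $\delta=\epsilon\gamma C_0$ and $N=\epsilon\gamma q/q_0$. The interval $[d+1,T]$ contains at least $T/4\delta$ non-overlapping intervals $[\ell-\delta,\ell+\delta]$. By (8), for one of them and for infinitely many $q$,
$$\length\Lambda(U_q(\ell+\delta))/\Lambda(U_q(\ell-\delta))\le\frac{16\delta}r\,q^{d+1}\chi(q).$$
Fix this $\ell$. The elements of $U_q(\ell)$ which vanish on $\epsilon qB_1$ form a space $f^NU'$, with $U'\subset U_q(\ell+\delta)$. Put $U''=U_q(\ell-\delta)$. Then $u^NU''\subset U'$.

The determinant of multiplication by $u^N$ on the $K^q$-space $V_q$ is $u^{Nq^{d+1}\chi(q)}$. By (7), this multiplication changes lengths by at most $\frac{2\delta}rq^{d+1}\chi(q)$. So (6) gives
$$\dim U'/(u^NU''+F^qU')\le\frac{18\delta}r\,q^{d+1}\chi(q).$$
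By (7) we also have $(fu)^NF^{a-\epsilon\gamma q}U''\subset F^aU_q(\ell)$. Using (5) and summing over $a\le q$, we get
$$\Sigma(f^NU')\le\binom{(1-\epsilon\gamma)q+d+1}{d+2}\chi(q)+\frac{18\delta}r\,q^{d+2}\chi(q).$$
Since $r>R$, it follows that $e(\epsilon)/e\le(1-\epsilon\gamma)^{d+2}+\epsilon$. For small $\epsilon$ this contradicts (9), because $(d+2)^2-1>(d+1)(d+2)+1$.
\end{proof}

\section{Semi-ampleness}
\subsection{Choice of a model}
\begin{lemma}\label{l-model}
Let $Z$ be a normal projective variety and $U\subset Z$ a dense open set. Let $Q$ be a $\Q$-Cartier b-divisor which is nef over $Z$ and zero over $U$. Then $Q$ descends to a model which is isomorphic to $Z$ over $U$.
\end{lemma}
\begin{proof}
Let $\pi:V\to Z$ be a model carrying $Q$. We allow two operations. We may replace $Z$ and $V$ by normalized blow ups with centers over $Z\setminus U$. We may also subtract from $Q$ a $\Q$-Cartier divisor of $Z$ supported on $Z\setminus U$.

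For a closed set $T\subset U$, let $\bar T$ be its closure in $Z$, and let $V_T$ be the closure of $\pi^{-1}(T)$. We show by Noetherian induction that these operations can make $\Supp Q$ disjoint from $V_T$. The case $T=U$ is the lemma.

Choose a closed set $T_1\subsetneq T$ such that $T\setminus T_1$ is smooth and irreducible, and $\pi$ is flat over it. By induction we may assume that $\Supp Q$ is disjoint from $V_{T_1}$. Let $\mathcal J$ be the ideal of $Z\setminus U$. Near $\Supp Q$ we have $\mathcal J^N\cO_V\subset\mathcal I_{\bar T_1}\cO_V$ for $N\gg0$. So after blowing up $\mathcal I_{\bar T_1}+\mathcal J^N$, the set $\pi(\Supp Q)$ is disjoint from $\bar T_1$. By flattening \cite[5.2.2]{RG71}, we may assume that $T^\circ=\bar T\setminus\bar T_1$ is normal and that $V_T$ is flat over it.

The generic fiber of $V_T\to T^\circ$ is geometrically connected, and $Q|_{V_T}$ is vertical and relatively nef. Apply Zariski's lemma to each component of the geometric generic fiber, and compare along the intersections of the components. It follows that $Q$ has the same value on all valuations of $V_T$ extending a given valuation of $T^\circ$. Taking norms along local finite flat multisections, we see that these values define a $\Q$-Cartier divisor $Q_T$ on $T^\circ$. Its support lies in $\pi(\Supp Q)$.

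After scaling, $Q_T$ is Cartier. It is the difference of the divisors of the ideals $\cO(-Q_T)\cap\cO$ and $\cO(Q_T)\cap\cO$. Lift these to ideals on $Z$ with the same zero sets, blow them up, and subtract the corresponding difference from $Q$. Now $Q$ is zero on the normalization of $V_T$.

Finally write $Q=Q_+-Q_-$ and blow up $\cO_V(-Q_+)+\cO_V(-Q_-)$. Then at each point a local equation of $Q$, or its inverse, is regular. It is a unit on the normalization of $V_T$, and hence a unit along $V_T$.
\end{proof}

\subsection{The results of Keel and of Cascini--Tanaka}
We use the following facts about projective schemes over $k$.
\begin{enumerate}
\item[(K1)] A nef line bundle is semi-ample if it is semi-ample on the reduced closure of the union of the subvarieties on which it is not big \cite[0.2]{Keel99}.
\item[(K2)] A line bundle is relatively semi-ample if it is semi-ample on every fiber \cite[1.1]{CT20}.
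\item[(K3)] Let $T'\to T$ be proper and surjective. Suppose that a section of the pull-back of a line bundle takes equal values at any two points of the same fiber. Then some $p^e$-th power of it descends to $T$ \cite[4.1]{BS17}.
\end{enumerate}

\begin{prop}\label{p-keel}
Let $P$ be a nef Cartier divisor on a projective variety $V$. Suppose that
\begin{enumerate}
\item $P$-equivalence is a closed subset of $V\times V$,
\item $P$ is torsion on each equivalence class, with its reduced structure, and
\item $P$ is big on every subvariety which is not covered by $P$-trivial curves.
\end{enumerate}
Then $P$ is semi-ample.
\end{prop}
\begin{proof}
We show by Noetherian induction that $P|_T$ is semi-ample for every closed set $T$ which is a union of classes.

By (1), the classes in $T$ form a constructible subset of the Hilbert scheme. Partition it into irreducible locally closed sets $Q_i$, with $Q_0$ of maximal dimension. By (1) again, each fiber of the universal family over the closure $\bar Q_i$ is connected and lies in one class. The classes containing a fiber over some $\bar Q_i\setminus Q_i$ form a constructible set of dimension $<\dim Q_0$. Remove its closure from $Q_0$, and call the rest $Q^\circ$.

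Let $\mathcal T\to\bar Q_0$ be the universal family, and put $\partial=\bar Q_0\setminus Q^\circ$. The classes not in $Q^\circ$ form a closed set $T_1\subsetneq T$, namely the image of the families over $\partial$ and over the other $\bar Q_i$. The preimage of $T_1$ in $\mathcal T$ is $\mathcal T_\partial$. Each point of $T\setminus T_1$ has exactly one preimage.

By (2), $P$ is torsion on the closed fibers of $\mathcal T\to\bar Q_0$. As $k$ is uncountable, it is torsion on all fibers. Replace $\bar Q_0$ by the Stein factorization, which is finite and bijective over it. By (K2), a multiple of $P$ is pulled back from a nef divisor $P_Q$ on $\bar Q_0$.

Applying (3) to multisections, we see that $P_Q$ is big on every subvariety meeting $Q^\circ$. By induction and (K3), $P_Q|_\partial$ is semi-ample. So $P_Q$ is semi-ample by (K1). Let $\bar Q_0\to Q'$ be the associated contraction, and let $\partial'$ be the image of $\partial$. All the non-trivial fibers of this contraction lie in $\partial$.

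A power of any section on $T_1$ descends to $\partial'$ by (K3). A further power extends to $Q'$, by ampleness. Pull it back to $\mathcal T$ and apply (K3) to $T_1\sqcup\mathcal T\to T$. This extends a power of the section to $T$. In the same way, a section on $Q'$ vanishing on $\partial'$ glues with the zero section on $T_1$. These sections have no common zero.
\end{proof}

\subsection{Semi-ampleness for fibered pairs}
\begin{thm}\label{t-sa}
Let $(W,B)$ be a fibered pair such that $\Bm(L)$ is disjoint from $\Nklt(W,B)$. Then $\bP(L)$ is $\Q$-Cartier and semi-ample. In particular, the log canonical ring of a projective klt pair of log general type is finitely generated.
\end{thm}
\begin{proof}
By \eqref{p-index}, \eqref{t-descent} and \eqref{l-model}, $\bP(L)$ descends to a nef $\Q$-divisor $P$ on a model $V\to Z$ which is an isomorphism over $U$. Let $P_1$ be a Cartier multiple of $P$. By Fujita vanishing, there is an ample divisor $H$ on $V$ such that $|H+jP_1|$ is free for all $j\ge0$. Since $P-A$ is effective and zero over $U$, we can write $cP\sim_\Q H+G'$, where $G'\ge0$ contains the image of no lc center.

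Let $Y$ be a log resolution of $(W,B)$ which maps to $V$, and let $\Delta$ be the positive part of the crepant pull-back of $B$. By \eqref{l-num},
$$K_Y+\Delta\sim_\Q P+N,\qquad N=N_\sigma(K_Y+\Delta).$$
Fix a rational $\lambda>0$ such that $(Y,\Delta+2\lambda G')$ is lc.

Let $\bar V$ and $\bar Y$ be the bundles $\PP(\cO\oplus\cO(P_1))$ over $V$ and $Y$, with sections $T_0$ and $T_\infty\sim T_0+P_1$. Put $V^*=\bar V\setminus(T_0\cup T_\infty)$. The divisors $T_\infty$ and $M=P_1+T_\infty$ are nef. A complete curve meeting $V^*$ is $M$-trivial if and only if it lies in $V^*$. Let $C$ be the sum of $\dim\bar Y$ and the maximal multiplicity of $N$ at a point. Fix an integer $a$ with $\lambda a>2C+3$.

\smallskip\noindent\textbf{Step 1: an ideal at each point.}
Let $l$ bound the length of $\cO_x/\fm_x^a$ for all $x\in V^*$. Consider the spaces
$$\bigoplus_{|j-l-1|\le i}H^0(V,H+jP_1)z^j,\qquad0\le i\le l+1.$$
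Two consecutive ones have the same image in $\cO_x/\fm_x^a$. Take the kernel on the larger one. It is a subsystem of $|H+(l+1-i)P_1+2iT_\infty|$ whose elements have arbitrary lowest and highest coefficients. So it has no base point on $T_0\cup T_\infty$.

Let $Z_x$ be the connected component of its base locus through $x$, and let $\fa_x\subset\fm_x^a$ be the part of the base ideal supported on $Z_x$. Then $Z_x$ is complete and lies in $V^*$. Its degree is bounded independently of $x$.

Let $E_x$ be the exceptional divisor of the blow up of $\fa_x$. The divisor $H+(2l+2)M-E_x$ is nef, since the curves in the other components of the base locus do not meet $E_x$. So $2H+(2l+3)M-E_x$ is ample. Thus for $j\gg0$ there is a subsystem of $|j(2H+(2l+3)M)|$ with base ideal $\fa_x^j$.

\smallskip\noindent\textbf{Step 2: separation.}
Suppose that $Z_x\cap Z_{x'}=\emptyset$. Then the subsystems for $x$ and $x'$ span a free system. Use \eqref{l-bertini} to add members of it, with total coefficient $\lambda/j$, to $\Delta+T_0+T_\infty+2\lambda G'$. We get an lc pair on $\bar Y$ with log canonical class $P'+N$, where
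$$P'=(1+2\lambda c)P+\lambda(2l+3)M.$$
The divisor $P'$ does not depend on $x$ or $x'$, and it has the same trivial curves as $M$. We have $N_\sigma(tP+N)=N$ on $Y$ for all $t\ge1$. Decomposing sections into homogeneous parts, we get $N_\sigma(P'+N)=N$ on $\bar Y$.

Pick points $y,y'\in\bar Y$ over $x,x'$, and blow them up, with exceptional divisors $E,E'$. Take as boundary the positive part of the crepant pull-back. The negative part of the new log canonical divisor has multiplicity $\le C$ along $E$ and $E'$. To keep the total transforms of the added members inside the boundary, we perform this construction on $\Delta+T_0+T_\infty+2\lambda G'$ first, and apply \eqref{l-bertini} on the blow up.

Each added member is defined by the sum of a section vanishing to order $aj$ on $E$ and a section vanishing to order $aj$ on $E'$. So the boundary has weight $\ge\lambda a$. The two subsystems also show that $P'-\lambda aE$ and $P'-\lambda aE'$ are pseudo-effective. Hence \eqref{p-sep} applies. Since $\bar Y\to\bar V$ has connected fibers, we conclude that
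\begin{enumerate}
\item[(a)] $x$ and $x'$ are not $M$-equivalent, and
\item[(b)] $P'\cdot\Gamma\ge\mult_y\Gamma$ for every irreducible curve $\Gamma\subset\bar Y$ through $y$ and $y'$.
\end{enumerate}
For (b), note that by (V4) the point $y'$ lies outside $\Bm(P'-E)$ on the blow up of $y$ alone.

\smallskip\noindent\textbf{Step 3: the hypotheses of \eqref{p-keel}.}
By (a), two $M$-equivalent points $x,x'$ of $V^*$ lie on the connected set $Z_x\cup Z_{x'}$. So they are joined by a connected $M$-trivial curve of bounded degree.

Let $X\subset\bar V$ be a subvariety which meets $V^*$ and is not covered by $M$-trivial curves. Let $X'\subset\bar Y$ be generically finite over $X$, let $y\in X'$ be very general, and let $x$ be its image. Every curve in $X'$ through $y$ contains a point whose image $x'\in V^*$ is not equivalent to $x$. Then $Z_x\cap Z_{x'}=\emptyset$. By (b), the Seshadri constant of $P'|_{X'}$ at $y$ is at least $1$. So $M$ is big on $X$.

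Applying this to the preimages of subvarieties of $V$ gives condition (3) of \eqref{p-keel}. Applying it to the preimage of a $P$-trivial curve shows that every such curve is dominated by a complete curve in $V^*$. Using the action of $\mathbb G_m$, we can then lift chains of $P$-trivial curves. So each $M$-class in $V^*$ maps onto a $P$-class in $V$. In particular, $P$-equivalent points are joined by connected $P$-trivial curves of bounded degree, which gives (1).

Finally, an $M$-class is complete, so it is finite over its image. The fibers are the orbits of its finite stabilizer in $\mathbb G_m$. By (K3), a power of the tautological trivialization of $P_1$ on the class descends to the image. This gives (2). So $P$ is semi-ample by \eqref{p-keel}.
\end{proof}

\section{On the minimal model program for log canonical pairs}\label{s-mmp}
\subsection{The MMP with scaling}\label{ss-scaling}
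Let $(Y,\Delta)$ be a projective snc lc pair of dimension $n$. Let $L$ be a pseudo-effective $\Q$-divisor such that $L-(K_Y+\Delta)$ is nef. Let $H$ be an ample $\Q$-divisor, and put $\bP_\lambda=\bP(L+\lambda H)$ for $\lambda>0$.

Given rational $\lambda,\lambda'>0$, form the bundle
$$\PP\big(\cO(r(L+\lambda H))\oplus\cO(r(L+\lambda'H))\big)$$
for a divisible $r$. Take as boundary $\Delta$ plus the two sections. Then $\frac1r\cO(1)$ is the sum of the log canonical divisor and an ample divisor. So it is the log canonical divisor of a klt pair, and it is big. By \eqref{t-sa}, the bigraded section ring of $L+\lambda H$ and $L+\lambda'H$ is finitely generated.

The standard chamber decomposition of such a ring (see \cite[4.7]{ELMNP06}, whose proof is independent of the characteristic) gives rational numbers $\lambda_0>\lambda_1>\cdots\to0$ such that $\bP_\lambda$ is affine linear and semi-ample on each $[\lambda_{i+1},\lambda_i]$. Let $X_i$ be the ample model for the interior of this interval, and let $X_i'$ be the ample model for $\lambda_{i+1}$. We may assume that $X_0=Y$. We call
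$$X_i\to X_i'\leftarrow X_{i+1}$$
the \emph{$i$-th step}. Some steps may be trivial.

The maps $Y\dashrightarrow X_i$ are birational contractions, and $L+\lambda H-\bP_\lambda$ is effective and exceptional over the corresponding ample model. The push-forwards $L_i$ and $H_i$ of $L$ and $H$ to $X_i$ are $\Q$-Cartier, and $\bP_\lambda=L_i+\lambda H_i$ on the $i$-th interval.

The divisors $-L_i$ and $L_{i+1}$ are ample over $X_i'$. By the negativity lemma (cf. \cite[3.38]{KM98}) we have the following.
\begin{enumerate}
\item[(N)] On a common model, $L_i-L_{i+1}=\lambda_{i+1}(H_{i+1}-H_i)$ is effective. Its support is the full preimage of the locus in $X_i'$ over which one of the two morphisms is not an isomorphism.
\end{enumerate}

The next lemma replaces the bound on the lengths of extremal rays.

\begin{lemma}\label{l-length}
Suppose that $L=K_Y+\Delta+A+\beta M$, where $A$ is nef, $K_Y+\Delta+A$ is pseudo-effective, $|M|$ is free and $\beta\ge2n+3$. Then all the $X_i$ and $X_i'$ map to the image of $|M|$. Consequently
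$$\bP(L+\lambda H+cM)=\bP_\lambda+cM\qquad\text{for all }\lambda>0,\ c\ge0.$$
\end{lemma}
\begin{proof}
We may assume that $n\ge2$. Suppose that $X_i$ maps to the image of $|M|$. It suffices to show that every fiber of $X_i\to X_i'$ is contracted by $|M|$. If not, pick points $x,x'$ in one fiber which are separated by $|M|$.

Choose a klt boundary $\Q$-linearly equivalent to $\Delta+A+\lambda_{i+1}H$, and let $\Gamma$ be its push-forward to $X_i$. Since $L+\lambda_{i+1}H\ge\bP_{\lambda_{i+1}}$, the pair $(X_i,\Gamma)$ is klt. The divisor $K_{X_i}+\Gamma$ is big, and $P=K_{X_i}+\Gamma+\beta M$ is nef and pulled back from $X_i'$.

The lc threshold of $\fm_x$ is at most $n$. Otherwise, take $n+1$ linear combinations of generators of $\fm_x$ with algebraically independent coefficients. On a log resolution of $\fm_x$ their strict transforms are regular and have simple normal crossings with the boundary. So adding $n$ of them, and a small multiple of the last one, keeps the pair lc near $x$. Repeated adjunction then gives an lc curve with a coefficient $>1$, which is absurd.

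Thus there is a divisor $E_0$ over $x$ with $A_{X_i,\Gamma}(E_0)\le n\ord_{E_0}(\fm_x)$. Let $\mu$ be large and divisible. Blow up a general point of $E_0$ with weights $(\mu/\ord_{E_0}(\fm_x),1,\dots,1)$. We get a divisor $E$ with $\ord_E(\fm_x)=\mu$ and $A_{X_i,\Gamma}(E)\le(n+1)\mu$. Choose $E'$ over $x'$ in the same way.

Take a log resolution containing $E$ and $E'$. Let $B$ be the positive part of the crepant pull-back of $\Gamma$, plus members of $|M|$ with total coefficient $\beta$ \eqref{l-bertini}. Then $K+B\sim_\Q P+N$, where $N\ge0$ is exceptional and has multiplicity $\le(n+1)\mu$ along $E$ and $E'$. Every section of $M$ is the sum of one vanishing at $x$ and one vanishing at $x'$. So $B$ has weight $\ge\beta\mu>2(n+1)\mu+3$. By \eqref{p-sep}, a very general point of $E'$ is not $P$-equivalent to $E$. But $E$ and $E'$ lie in one connected fiber over $X_i'$, a contradiction.

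The last assertion holds because $M$ is then pulled back from the ample model.
\end{proof}

\begin{lemma}\label{l-linear}
Let $(W,B)$ be a projective dlt pair and $A$ a nef $\Q$-divisor. Put $L=K_W+B+A$. Suppose that $\bP(L)$ is semi-ample, that the stable base locus of $L$ contains no lc center, and that $\sigma_v(L)=L(v)-\bP(L)(v)$ for all $v$. Then for $H$ ample, $\bP(L+\lambda H)$ is an affine linear function of $\lambda$ for $0<\lambda\ll1$.
\end{lemma}
\begin{proof}
Take a log resolution $Y\to W$ which is an isomorphism at the generic points of the lc centers, and on which $\bP(L)$ descends to a divisor $P$. Let $\Delta$ be the positive part of the crepant pull-back of $B$. Then $L_Y=K_Y+\Delta+A=P+N$, with $N=N_\sigma(L_Y)$. The pull-back of $H$ is the sum of an ample divisor and a small effective divisor which can be added to $\Delta$ keeping it snc and lc.

By \eqref{l-length}, there is a $\beta$ such that for all small rational $t>0$ and all $c\ge\beta$,
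$$\bP(L_Y+cP+tH)=\bP(L_Y+\beta P+tH)+(c-\beta)P.$$
In particular the negative part does not depend on $c\ge\beta$. Since $N_\sigma(L_Y+\beta P)=N$, we can fix $t$ so small that the support of this negative part contains $\Supp N$. Then $N$ is exceptional over the ample models, so adding $cN$ does not change the left side. Hence $\bP((1+c)L+tH)$ is affine linear in $c\ge\beta$. Divide by $1+c$ and put $\lambda=t/(1+c)$.
\end{proof}

\subsection{Special termination and the existence of flips}
\begin{proof}[Proof of \eqref{t-fg}]
We may assume that $Z$ is affine. Let $\bar Z$ be a normal projective compactification. Choose a smooth projective $Y\to\bar Z$ whose part over $Z$ is a log resolution of $(X,B)$. Over $Z$ write $K_Y+\Delta=K_X+B+F$, where $\Delta,F\ge0$ have no common component, and take closures in $Y$. We may assume that $\Delta$ has simple normal crossings with the divisor over $\bar Z\setminus Z$. Then every stratum of $\lfloor\Delta\rfloor$ meets the part over $Z$.

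Let $M$ be the pull-back of a very ample divisor on $\bar Z$, and put $L=K_Y+\Delta+\beta M$ with $\beta\gg0$. After shrinking $U$ around the generic points of the images of the lc centers which meet $f^{-1}(U)$, we have
$$L\sim_\Q M+G,\qquad G\ge0,\qquad G=F\text{ over }U.$$
Form the models $X_i$ of Subsection \ref{ss-scaling}. By \eqref{l-length}, all the steps are over $\bar Z$. By (N), log discrepancies do not decrease. So the pairs $(X_i,\Delta_i)$ are dlt, and their lc centers are the transforms of those strata at whose generic points the first $i$ steps are isomorphisms.

Call a stratum \emph{permanent} if all the steps are isomorphisms at its generic point. We also count $Y$ as a permanent stratum. A permanent stratum is not contained in $\Bm(L)$.

Every permanent stratum meets the preimage of $U$. Indeed, otherwise each of its points over $Z$ is joined to an $(L-F)$-negative curve by curves contracted in $X$. By (V4), the stratum then lies in $\Bm(L-F)$. This set is contained in $\Bm(L)$, because $F\le N_\sigma(L)$.

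For $i\gg0$ the divisor $F$ has been contracted, and all the lc centers of $X_i$ are permanent. From then on $L_i\sim_\Q M$ over $U$, so the steps are isomorphisms over $U$.

\begin{claim}
For every permanent stratum $S$ and all $i\gg0$, the $i$-th step is an isomorphism near the transform of $S$.
\end{claim}
\begin{proof}
We use induction on $\dim S$. The case of a point is clear. Let $S_i$ be the normalization of the transform of $S$, and define $(S_i,B_i)$ by iterated adjunction. The b-divisors $L_i$ and $\bP_\lambda$ restrict to $\Q$-Cartier b-divisors of $k(S)$. Writing $A_i=A_{S_i,B_i}$, we have
$$A_i(v)=A_0(v)+(L-L_i)|_S(v).$$
By (N), the pair $(S_i,B_i)$ is dlt. For $i\gg0$ its lc centers are the permanent strata properly contained in $S$. Also by (N), it suffices to prove that $L_i|_S$ is eventually constant. By induction, there is an $i_0$ such that all later steps are isomorphisms near $\Nklt(S_i,B_i)$ and over $U$.

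Consider the valuations $v$ which are divisors on some $S_j$ with $j\ge i_0$, and for which $A_i(v)$ is not constant for $i\ge i_0$. They satisfy $A_{i_0}(v)\le1$. Their centers on $S_{i_0}$ lie neither in the non-klt locus nor over $U$. So there are only finitely many of them \cite[2.36]{KM98}.

The coefficients of the $B_i$ which are less than $1$ have the form $(m-1+\sum k_lb_l)/m$, where the $b_l$ are the coefficients of $\Delta$ and $m\ge1$, $k_l\ge0$ are integers \cite[3.45]{Kollar13}. This set satisfies the descending chain condition, while the numbers $1-A_i(v)$ are non-increasing. So each of the finitely many valuations above either has eventually constant log discrepancy, or is eventually not a divisor on $S_i$.

Increasing $i_0$, we may therefore assume that $(L_i-L_{i+1})|_S$ is exceptional over $S_j$ for all $i,j\ge i_0$. Put $W=S_{i_0}$, and let $L_W$ and $H_W$ be the restrictions of $L_{i_0}$ and $H_{i_0}$. For $j\ge i_0$ and $\lambda\in(\lambda_{j+1},\lambda_j)$, (N) gives
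$$L_W+\lambda H_W-\bP_\lambda|_S=\sum_{i_0\le i<j}(1-\lambda/\lambda_{i+1})(L_i-L_{i+1})|_S.$$
The right side is effective, exceptional over $S_j$, and zero near $\Nklt(W,B_{i_0})$. The divisor $\bP_\lambda|_S$ is ample on $S_j$. Hence
$$\bP(L_W+\lambda H_W)=\bP_\lambda|_S.$$
For $\lambda$ in the interior of the $i_0$-th interval, $L_W+\lambda H_W$ is ample. So for smaller $\lambda$ these divisors are proportional to small ample perturbations of $L_W$. It follows that $\Bm(L_W)$ is disjoint from $\Nklt(W,B_{i_0})$.

Use \eqref{l-bertini} to add a divisor of class $\beta M$ to $B_{i_0}$, without changing the lc centers. The resulting pair is fibered over the Stein factorization of $W\to\bar Z$. Indeed, $L_W\sim_\Q M+G|_W$, the divisor $G|_W$ is effective and zero over $U$, and all the lc centers meet the preimage of $U$. By \eqref{t-sa}, $\bP(L_W)$ is semi-ample.

By \eqref{l-num} and \eqref{l-linear}, $\bP_\lambda|_S$ is affine linear for small $\lambda$. Its constant term on the $j$-th interval is $L_j|_S$. So $L_j|_S$ is eventually constant.
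\end{proof}

Take $S=Y$. The proof of the claim shows that $\bP(L_i)$ is semi-ample for $i\gg0$. The claim itself shows that $L_i$ is nef for $i\gg0$. By \eqref{l-num}, $L_i$ is then semi-ample. So $K_{X_i}+\Delta_i$ is semi-ample over $\bar Z$.

The difference $L-L_i$ is effective and exceptional over $X_i$, and $F$ is effective and exceptional over $X$. Hence in sufficiently divisible degrees the algebra in \eqref{t-fg} equals the relative section algebra of $K_{X_i}+\Delta_i$ over $Z$. It is therefore finitely generated.
\end{proof}

\begin{proof}[Proof of \eqref{t-flip}]
We may assume that $Z$ is affine. Every point of ${\rm Ex}(f)$ lies on a contracted curve, and $K_X+B$ is negative on such a curve. Choose a dense open set $U\subset Z\setminus f({\rm Ex}(f))$ over which $K_X+B\sim_\Q0$, and which contains the images of the generic points of the lc centers not contained in ${\rm Ex}(f)$. By \eqref{t-fg}, the algebra $\bigoplus f_*\cO_X(\lfloor m(K_X+B)\rfloor)$ is finitely generated. Its relative Proj is the flip of $f$ \cite[6.2, 6.4]{KM98}.
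\end{proof}

\end{document}
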